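\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\O{\Omega}
\def\R{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\cF{\mathcal{F}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cA{\mathcal{A}}
\def\bp{\mathbf{p}}
\def\bs{\mathbf{s}}
\def\e{\epsilon}
\def\Div{\operatorname{div}}
\def\supp{\operatorname{supp}}
\def\cp{\mathrm{c}}
\begin{document}
\title[Density of Solenoidal Test Fields]{Density of Solenoidal Test Fields in Domains with Arbitrary Boundary via Local Eigenvalue Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that smooth, compactly supported, divergence free vector fields are dense among the divergence free fields in $W^{1,q}_0(\O)^d$ for every open set $\O\subset\R^d$ of finite measure, every $d\geq2$ and every $q\in[2,\infty)$. The case $q=2$ answers a question that goes back to Heywood: the velocity in the Stokes problem is unique in every bounded domain. The proof combines a coarse space selected by local eigenvalue problems with a divergence free matrix cutoff whose energy is bounded by the capacity of the set on which it must vanish.
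\end{abstract}
\maketitle

\section{Introduction}\label{sec:Introduction}
Let $\O\subset\R^d$ $(d\geq2)$ be an open set of finite measure. Given $f\in H^{-1}(\O)^d$, the Stokes problem asks for $u\in H^1_0(\O)^d$ and a distribution $p$ such that
\begin{equation}\label{eq:Stokes}
 -\Delta u+\nabla p=f\quad\text{and}\quad \Div u=0\qquad\text{in }\O.
\end{equation}
Two spaces of divergence free fields are attached to this problem. We fix $q\in[2,\infty)$, put $\cV(\O)=\{v\in C_c^\infty(\O)^d:\,\Div v=0\}$, and define
\begin{equation*}
 V_q(\O)=\text{the closure of $\cV(\O)$ in $W^{1,q}_0(\O)^d$},\qquad
 \hat V_q(\O)=\{v\in W^{1,q}_0(\O)^d:\,\Div v=0\}.
\end{equation*}
\begin{remark}\label{rem:Notation}\rm
Functions in $W^{1,q}_0(\O)$ are extended by zero. We write $\|\cdot\|_q$ for the norm of $L^q(\R^d)$, $q'$ for the conjugate exponent, $D$ for the open unit ball and $\bS$ for the unit sphere. Unless stated otherwise, $C$ depends only on $d$, $q$ and finitely many fixed smooth cutoff functions. Background on Sobolev spaces and traces can be found in \cite{AF}.
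\end{remark}

Problem \eqref{eq:Stokes} has exactly one solution $u\in V_2(\O)$, and any element of $\hat V_2(\O)$ orthogonal to $V_2(\O)$ in the Dirichlet inner product can be added to it. The velocity is therefore unique if and only if $V_2(\O)=\hat V_2(\O)$. Heywood \cite{Heywood} observed that this identity requires proof, and that it fails for two half-spaces joined by an aperture. Whether it holds for every bounded domain is a long-standing question (cf. \cite[Section~III.4]{Galdi} and \cite{DW}).

The identity is classical for bounded Lipschitz domains (cf. \cite{LS,Temam,Galdi}). The usual proofs rely on a bounded right inverse of the divergence, which exists on John domains \cite{Bogovskii,ADM} but not in general. In the plane one can pass to a stream function and use spectral synthesis (cf. \cite{AH}). In this way \v{S}ver\'ak \cite{Sverak} treated planar domains whose complement has finitely many components. Del Nin and Wu \cite{DW} also allow Ahlfors regular pieces in the complement and, for $q>2$, planar domains whose boundary has zero area. These are the closest results known to us.

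Our main result (Theorem~\ref{thm:Main}) is that
\begin{equation}\label{eq:Main}
 V_q(\O)=\hat V_q(\O)
\end{equation}
in every dimension and with no condition on $\partial\O$.

Our use of an eigenvalue threshold follows the spectral multiscale method of Brenner, Garay and Sung \cite{BGS}, which builds on \cite{GE,CEL}. They solve a scaled eigenvalue problem on each coarse cell and compare the eigenvalues with a fixed threshold. Modes below the threshold become coarse degrees of freedom in a nonconforming auxiliary space. What lies above it satisfies a Poincar\'e-Friedrichs inequality that is independent of the medium. The two scales are linked by dual functions and by correctors obtained from a geometrically convergent iteration. We regard $\R^d\setminus\O$ as a medium of infinite contrast, and we use a similar threshold to select a coarse space for the pressure at all dyadic mesh sizes at once.

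The difficulty is that a scalar eigenvalue problem ignores the divergence constraint. We overcome it by averaging over straight lines. An obstacle of small capacity has shadows of small capacity, and the half derivative lost by restricting to the plane of a shadow is regained by the averaging. Apart from \cite{BGS}, we borrow the velocity averaging lemma \cite{GLPS,DLM}, the form of Bogovski\u{\i}'s operator \cite{Bogovskii}, the relation between local eigenvalues and capacity \cite{Mazya}, Wannebo's device for Hardy inequalities \cite{Wannebo}, and the truncation of potentials from the theory of electrical networks \cite{LP}.

Section~\ref{sec:Auxiliary} contains the local eigenvalue problems. The cutoff is constructed in Section~\ref{sec:Cutoff} and the corrector in Section~\ref{sec:Corrector}. They are used in Section~\ref{sec:Pressure} to define a coarse pressure, whose analysis in Section~\ref{sec:Analysis} gives \eqref{eq:Main}. Consequences for \eqref{eq:Stokes} are drawn in Section~\ref{sec:Consequences}, and Section~\ref{sec:Conclusions} records what remains open. The averaging lemma is proved in Appendix~\ref{append:Averaging}.

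\section{The Auxiliary Space}\label{sec:Auxiliary}
A \emph{node of generation} $n\geq0$ is a point $z\in2^{-n}\mathbb{Z}^d$ together with the label $n$. We put $r_z=2^{-n}$, denote by $D_z$ the open ball with center $z$ and radius $5\sqrt d\,r_z$, and write $tD_z$ for its concentric dilates. Fix a smooth $\phi\geq0$ supported in $[-1,1]^d$ whose integer translates sum to $1$, and let $\phi_z(x)=\phi((x-z)/r_z)$. Two nodes are \emph{adjacent}, written $y\sim z$, if their generations differ by at most one and the supports of $\phi_y$ and $\phi_z$ meet.

\subsection{The Local Eigenvalue Problems}
Let
\begin{equation}\label{eq:Eigenvalue}
 \lambda_z=\inf\Big\{r_z^q\int_{2D_z}|\nabla v|^q\,dx:\ v\in C_c^\infty(\O),\ \int_{2D_z}|v|^q\,dx=1\Big\},
\end{equation}
where $\inf\emptyset=\infty$. For $q=2$ this is the bottom of the spectrum of the scaled Laplacian, with a Dirichlet condition on $\partial\O$ and a natural condition on $\partial(2D_z)$.

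Let $\gamma\in(0,1)$ be a threshold. It will be subject to finitely many smallness conditions that depend only on $d$ and $q$, and the constants $C$ are independent of it until it is fixed in Section~\ref{sec:Pressure}. We call $z$ \emph{permeable} if $\lambda_z<\gamma^q$ and \emph{blocked} otherwise.

For a permeable node we put
\begin{equation*}
 \e_z=\lambda_z^{1/q}+\gamma r_z^2<2\gamma
\end{equation*}
and choose an approximate eigenfunction $\psi_z\in C_c^\infty(\O)$ whose quotient in \eqref{eq:Eigenvalue} is less than $\e_z^q$. By Poincar\'e's inequality on $2D_z$, it differs from its mean by at most $C\e_z\|\psi_z\|_{L^q(2D_z)}$. For small $\gamma$ we can therefore normalize the mean to be $1$, and then
\begin{equation}\label{eq:psi}
 \|\psi_z-1\|_{L^q(2D_z)}+r_z\|\nabla\psi_z\|_{L^q(2D_z)}\leq C\e_zr_z^{d/q}.
\end{equation}
\begin{remark}\label{rem:Finite}\rm
For small $\gamma$, \eqref{eq:psi} shows that at least half of $2D_z$ lies in $\O$. Since $|\O|<\infty$, each generation has only finitely many permeable nodes.
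\end{remark}

The auxiliary space of generation $n$ is spanned by the functions $\phi_z$ of its permeable nodes. Given numbers $\bs=(s_z)$ indexed by permeable nodes, we write
\begin{equation*}
 P_n\bs=\sum_{z\text{ permeable},\ r_z=2^{-n}}s_z\phi_z.
\end{equation*}

\subsection{An Estimate for the Blocked Nodes}
Let $y$ be blocked and $2\leq t\leq5$. It follows from \eqref{eq:Eigenvalue} and Poincar\'e's inequality on $tD_y$ that
\begin{equation}\label{eq:Friedrichs}
 r_y^{-q}\int_{tD_y}|v|^q\,dx\leq C\gamma^{-q}\int_{tD_y}|\nabla v|^q\,dx
 \qquad\forall\,v\in W^{1,q}_0(\O).
\end{equation}
These inequalities can be summed over all generations without loss. Let $\zeta_y$ be the function that equals $1$ on $4D_y$, vanishes outside $5D_y$, and is affine in $|x-y|$ in between.

\begin{lemma}\label{lem:Hardy}
Let $\cF$ be a finite set of blocked nodes with $r_y\leq r$ for $y\in\cF$. Put $S=\sum_{y\in\cF}\zeta_y^4$ and $O=\bigcup_{y\in\cF}5D_y$. Then every $v\in W^{1,q}_0(\O)$ satisfies
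\begin{equation*}
 \Big(\sum_{y\in\cF}r_y^{-q}\|v\|_{L^q(4D_y)}^q\Big)^{1/q}+\|v\nabla S\|_q+r^{-1}\|vS\|_q
 \leq C\gamma^{-2}\|\nabla v\|_{L^q(O)}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\eta_n$ be the sum of $\zeta_y^4$ over the nodes in $\cF$ of generation $n$, and put
$$S_n=\sum_{k\geq n}\eta_k\qquad\text{and}\qquad \mu=\max_n2^n\eta_n^{1/q}.$$
We have $\eta_n\leq\min\{C,(2^{-n}\mu)^q\}$ and $|\nabla\eta_n|\leq C2^n\eta_n^{3/4}$. Since $3q/4>1$, splitting the sum at $2^n\approx\mu$ gives $\sum_n2^n\eta_n^{3/4}\leq C\mu$. Hence
\begin{equation}\label{eq:mu}
 |\nabla S_n|+r^{-1}S\leq C\mu\qquad\text{and}\qquad
 \sum_{y\in\cF}r_y^{-q}\mathbf{1}_{4D_y}\leq C\sum_{n:\,\eta_n\geq1}2^{nq}\leq C\mu^q.
\end{equation}
It therefore suffices to bound $\|\mu v\|_q$.

Because $\zeta_y^4=\int_4^54(5-t)^3\mathbf{1}_{tD_y}\,dt$, the inequality \eqref{eq:Friedrichs} implies
$2^{nq}\int\eta_n|v|^q\leq C\gamma^{-q}\int\eta_n|\nabla v|^q$.
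We apply this to $ve^{-\beta S_n}$ with $0<\beta\leq1$ and obtain
\begin{equation}\label{eq:Wannebo}
 \int2^{nq}\eta_ne^{-q\beta S_n}|v|^q\,dx\leq
 C\gamma^{-q}\int\eta_ne^{-q\beta S_n}\big(|\nabla v|^q+\beta^q\mu^q|v|^q\big)\,dx.
\end{equation}
Since $\eta_n=S_n-S_{n+1}$, comparison with $\int_0^\infty e^{-q\beta s}\,ds$ yields $\sum_n\eta_ne^{-q\beta S_n}\leq\beta^{-1}\mathbf{1}_O$. On the other hand, if $n$ attains the maximum that defines $\mu(x)$, then $\eta_k(x)\leq2^{q(n-k)}\eta_n(x)$ for all $k$, so $S_n(x)\leq C$. Summing \eqref{eq:Wannebo} over $n$ thus gives
$$\|\mu v\|_q^q\leq C\gamma^{-q}\big(\beta^{-1}\|\nabla v\|_{L^q(O)}^q+\beta^{q-1}\|\mu v\|_q^q\big).$$
We take $\beta$ to be a small multiple of $\gamma^2$ and absorb the last term, which is finite. As $q\geq2$, the result is $\|\mu v\|_q\leq C\gamma^{-2}\|\nabla v\|_{L^q(O)}$.
\end{proof}

\section{A Divergence Free Cutoff}\label{sec:Cutoff}
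In this section and the next we work at unit scale. For a compact set $Z\subset\R^d$ let
$$\cp(Z)=\inf\{\|U\|_q+\|\nabla U\|_q:\ U\in C_c^\infty(\R^d),\ 0\leq U\leq1,\ U=1\text{ near }Z\}.$$
Thus $\cp(Z)^q$ is equivalent to the usual Sobolev capacity. We need three standard properties.
\begin{itemize}
\item[(i)] $\cp(Z_1\cup Z_2)\leq\cp(Z_1)+\cp(Z_2)$. To see this, use $1-(1-U_1)(1-U_2)$.
\item[(ii)] If $f$ is Lipschitz on $\bar D$ and $f\geq1$ on $Z\subset\bar D$, then $\cp(Z)\leq C\|f\|_{W^{1,q}(D)}$. To see this, extend $f$, pass to $\min\{1,2f_+\}$ and mollify.
\item[(iii)] If $\pi_\omega$ is the orthogonal projection onto $\omega^\perp$, where $\omega\in\bS$, then $\cp(\pi_\omega Z)\leq\cp(Z)$. Indeed, Steiner symmetrization about $\omega^\perp$ preserves $\|U\|_q$ and does not increase $\|\nabla U\|_q$ (cf. \cite{BS}). The symmetrized function equals $1$ near $\pi_\omega Z$, and it can be mollified.
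\end{itemize}

Our dual functions are probability densities that avoid a given small set. Fix a probability density $\theta\in C_c^\infty(D)$.
\begin{lemma}\label{lem:Dual}
If $\cp(Z)<\tau$ and $\tau$ is sufficiently small, then there is a probability density $\nu\in C_c^\infty(D\setminus Z)$ with $\|\nu\|_\infty\leq C$ and $\|\nu-\theta\|_{W^{1,q}}\leq C\tau$.
\end{lemma}
\begin{proof}
Take $U$ admissible for $\cp(Z)$ with $\|U\|_q+\|\nabla U\|_q<\tau$. Then $\int\theta U\leq C\tau$, and $\nu=\theta(1-U)/\int\theta(1-U)$ has the stated properties.
\end{proof}

Let $X=W^{1-1/q,q}(\R^d)$, which is the trace space of $W^{1,q}(\R^{d+1})$. We will use the following form of the velocity averaging lemma.
\begin{lemma}\label{lem:Averaging}
Every $f\in C_c^\infty(\R^d\times\bS)$ satisfies
$$\Big\|\int_\bS f(\cdot,\omega)\,d\omega\Big\|_{W^{1,q}}\leq
 C\sup_{\omega\in\bS}\big(\|f(\cdot,\omega)\|_X+\|\omega\cdot\nabla_xf(\cdot,\omega)\|_X\big).$$
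\end{lemma}

Next we construct a smooth indicator function of the lines that meet $Z$.
\begin{lemma}\label{lem:Lines}
Let $\cp(Z)<\e$. There is a function $h\in C^\infty(\R^d\times\bS)$ with $0\leq h\leq1$ and $\omega\cdot\nabla_xh=0$ such that $h(x,\omega)=1$ for all $x$ in a neighborhood of $Z$ and all $\omega$, and
\begin{equation}\label{eq:h}
 \sup_{\omega\in\bS}\|\zeta\,h(\cdot,\omega)\|_X\leq C_\zeta\,\e\qquad\forall\,\zeta\in C_c^\infty(\R^d).
\end{equation}
\end{lemma}
\begin{proof}
By (iii), for each $\omega_0$ there is a function $U$ admissible for $\cp(\pi_{\omega_0}Z)$ with $\|U\|_q+\|\nabla U\|_q<\e$. It satisfies $U(\pi_\omega x)=1$ for $\omega$ near $\omega_0$ and $x$ near $Z$. Cover $\bS$ by finitely many such neighborhoods, take a subordinate smooth partition of unity $(\kappa_i)$, and put
$$h(x,\omega)=\sum_i\kappa_i(\omega)U_i(\pi_\omega x).$$
The function $\zeta(x)U_i(\pi_\omega x)$ is the trace at $s=0$ of $\zeta(x)U_i(\pi_\omega x+s\omega)$. By Fubini's theorem the norm of the latter in $W^{1,q}(\R^{d+1})$ is at most $C_\zeta\e$, which proves \eqref{eq:h}.
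\end{proof}

\begin{lemma}\label{lem:Cutoff}
Let $\cp(Z)<\e$. There is a smooth symmetric matrix field $B$ on $\R^d$ that vanishes near $Z$ and satisfies $0\leq B\leq I$, $\|I-B\|_{W^{1,q}(3D)}\leq C\e$ and
\begin{equation}\label{eq:DivB}
 \Div(Bv)=B:\nabla v\qquad\text{for every smooth vector field $v$}.
\end{equation}
\end{lemma}
\begin{proof}
With $h$ from Lemma~\ref{lem:Lines}, we define
$$B(x)=\frac{d}{|\bS|}\int_\bS\big(1-h(x,\omega)\big)\,\omega\otimes\omega\,d\omega.$$
The columns of $B$ are divergence free because $\omega\cdot\nabla_xh=0$, and this is \eqref{eq:DivB}. Since $\frac{d}{|\bS|}\int_\bS\omega\otimes\omega\,d\omega=I$, we have $0\leq B\leq I$. Finally, take $\zeta=1$ on $3D$ and apply Lemma~\ref{lem:Averaging} to $f=\omega_i\omega_j\zeta h$. Both $f$ and $\omega\cdot\nabla_xf=\omega_i\omega_j(\omega\cdot\nabla\zeta)h$ are controlled by \eqref{eq:h}.
\end{proof}

\begin{remark}\label{rem:Drag}\rm
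Second moments of kinetic densities are a known source of divergence free positive tensors (cf. \cite{Serre}). The point of Lemma~\ref{lem:Cutoff} is the bound by capacity. For example, let $q=2$, $d\geq3$, $Z\subset\bar D$ and $|e|=1$. The field $(I-B)e$ is divergence free and equals $e$ near $Z$. It can be cut off in $3D\setminus2\bar D$ by Bogovski\u{\i}'s operator. It follows by scaling that the Stokes drag of any compact body is at most a constant times its Newtonian capacity. Up to constants, this is the relation proposed in \cite{HD}.
\end{remark}

\section{A Localized Corrector}\label{sec:Corrector}
We now solve the divergence equation in the presence of an obstacle $Z$ of small capacity. Since $Z$ may enclose cavities, the data have to vanish on a somewhat larger set.

\begin{theorem}\label{thm:Corrector}
There is a number $\e_0>0$, depending only on $d$ and $q$, with the following property. Let $Z\subset\bar D$ be compact and $\cp(Z)<\e\leq\e_0$. Then there is a compact set $Z'$ with $Z\subset Z'\subset\bar D$ and $\cp(Z')\leq C\e$ such that, for every $g\in C_c^\infty(D\setminus Z')$ with $\int g=0$, the equation $\Div w=g$ has a solution $w$ with compact support in $D\setminus Z$ and
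\begin{equation*}
 \|w\|_{W^{1,q}}\leq C\big(\|g\|_{W^{1,q}}+\e\|g\|_\infty\big).
\end{equation*}
\end{theorem}
\begin{proof}
Let $\delta\in(0,1)$ be a number to be chosen at the end, and assume that $\tau=\e/\delta$ is small. Until that choice all constants are independent of $\delta$.

Take $h$ from Lemma~\ref{lem:Lines}, fix $\zeta\in C_c^\infty(\R^d)$ with $\zeta=1$ on $\bar D$, and put
$$m(x)=\frac1{|\bS|}\int_\bS h(x,\omega)\,d\omega\qquad\text{and}\qquad Z'=\{x\in\bar D:\,m(x)\geq\delta\}.$$
As in Lemma~\ref{lem:Cutoff} we have $\|m\|_{W^{1,q}(D)}\leq C\e$, so $\cp(Z')\leq C\tau$ by (ii). Clearly $Z\subset Z'$. Let $\nu\in C_c^\infty(D\setminus Z')$ be the density from Lemma~\ref{lem:Dual}.

We will use the norms
$$|g|_X=\|g\|_X+\tau\|g\|_\infty\qquad\text{and}\qquad|g|_1=\|g\|_{W^{1,q}}+\tau\|g\|_\infty.$$
Both $X$ and $W^{1,q}$ satisfy $\|fg\|\leq C(\|f\|_\infty\|g\|+\|f\|\,\|g\|_\infty)$, so both norms satisfy
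\begin{equation}\label{eq:Product}
 |fg|\leq C\tau^{-1}|f|\,|g|.
\end{equation}
Since $\theta$ is smooth and $|\nu-\theta|_1\leq C\tau$, multiplication by any translate of $\nu$ is uniformly bounded in both norms. By \eqref{eq:h}, multiplication by $\zeta h(\cdot,\omega)$ or by $(\omega\cdot\nabla\zeta)h(\cdot,\omega)$ is uniformly bounded in $|\cdot|_X$.

\smallskip\noindent\emph{Step 1: An approximate solution.} For $g$ as in the theorem we define
\begin{align*}
 R_\pm g(x,\omega)&=\int_0^2g(x\pm t\omega)\,t^{d-1}\,dt,\\
 k(x,\omega)&=\int_0^\infty\!\!\int_0^\infty g(x-s\omega)\,\nu(x+t\omega)\,(s+t)^{d-1}\,ds\,dt,\\
 \cW g(x)&=\int_\bS\omega\,\big(1-h(x,\omega)\big)\,k(x,\omega)\,d\omega.
\end{align*}
For $h=0$ this is Bogovski\u{\i}'s formula. Only $s,t\leq2$ contribute to $k$. The field $\cW g$ is smooth, is supported in the convex hull of $\supp g\cup\supp\nu$, and vanishes on the neighborhood of $Z$ where $h=1$.

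Under the integral that defines $k$, the operator $\omega\cdot\nabla_x$ acts as $\partial_t-\partial_s$. Hence
\begin{equation}\label{eq:Transport}
 \omega\cdot\nabla_xk=g\,R_+\nu-\nu\,R_-g.
\end{equation}
For $x\in D$, polar coordinates give $\int_\bS R_+\nu\,d\omega=1$ and $\int_\bS R_-g\,d\omega=0$. Therefore
\begin{equation}\label{eq:Residual}
 \Div\cW g=g-Tg,\qquad Tg=g\,A_+\nu-\nu\,A_-g,\qquad A_\pm g=\int_\bS\zeta h\,R_\pm g\,d\omega.
\end{equation}
The residual $Tg$ is smooth, has mean zero, and is supported in $\supp g\cup\supp\nu$.

By \eqref{eq:Transport}, both $k$ and $\omega\cdot\nabla_xk$ are superpositions, with bounded total weight, of products of a translate of $g$ and a translate of $\nu$. The multiplier bounds and Lemma~\ref{lem:Averaging} thus yield
\begin{equation}\label{eq:WBound}
 \|\cW g\|_{W^{1,q}}\leq C|g|_X.
\end{equation}

\smallskip\noindent\emph{Step 2: A bound for $T$ in $|\cdot|_1$.} An integration by parts in $t$ shows that $\omega\cdot\nabla_xR_\pm g$, like $R_\pm g$, is a superposition of translates of $g$ with bounded total weight. Lemma~\ref{lem:Averaging} then gives $|A_\pm g|_1\leq C|g|_X\leq C|g|_1$ for every $g\in C_c^\infty(D)$.

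The $x$-derivatives of $R_+\theta$ are bounded uniformly in $\omega$, so \eqref{eq:h} and Lemma~\ref{lem:Averaging} also give $|A_+\theta|_1\leq C\tau$. Consequently
$|A_+\nu|_1\leq|A_+\theta|_1+C|\nu-\theta|_1\leq C\tau$. It now follows from \eqref{eq:Product} and \eqref{eq:Residual} that
\begin{equation}\label{eq:T1}
 |Tg|_1\leq C_1|g|_1.
\end{equation}

\smallskip\noindent\emph{Step 3: Contraction in $L^q$ and $L^\infty$.} On $D\setminus Z'$ we have $0\leq A_+\nu\leq Cm\leq C\delta$. For $x\in D$,
$$A_-g(x)=\int_DK(x,y)g(y)\,dy,\qquad
 K(x,y)=h\Big(x,\frac{x-y}{|x-y|}\Big)=h\Big(y,\frac{x-y}{|x-y|}\Big).$$
In polar coordinates, $\int_DK(x,y)\,dy\leq Cm(x)$ and $\int_DK(x,y)\,dx\leq Cm(y)$. Since $g$ and $\nu$ are supported where $m<\delta$, Schur's test yields
\begin{equation}\label{eq:T0}
 \|Tg\|_q\leq C_2\delta\|g\|_q\qquad\text{and}\qquad\|Tg\|_\infty\leq C_2\delta\|g\|_\infty.
\end{equation}

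\smallskip\noindent\emph{Step 4: The iteration.} We may assume $C_1,C_2\geq1$, and we choose $\delta=C_2^{-1}(2C_1)^{-q}$. From \eqref{eq:T1}, \eqref{eq:T0} and the interpolation inequality $\|g\|_X\leq C\|g\|_q^{1/q}\|g\|_{W^{1,q}}^{1-1/q}$ we find $|T^jg|_X\leq C2^{-j}|g|_1$. By \eqref{eq:WBound} the series $w=\sum_{j\geq0}\cW T^jg$ converges in $W^{1,q}$ and obeys the required bound, and $\Div w=g$ by \eqref{eq:Residual}. All of its terms are supported in one compact subset of $D\setminus Z$.
\end{proof}

\section{The Coarse Pressure}\label{sec:Pressure}
Let $\ell$ be a bounded linear functional on $W^{1,q}_0(\O)^d$ that vanishes on $\cV(\O)$. Since $|\O|<\infty$, the Friedrichs inequality holds, and $\ell(w)=\int F:\nabla w\,dx$ for some matrix field $F\in L^{q'}$. By de Rham's theorem (cf. \cite[Lemma~II.2.2.1]{Sohr}), applied in each component of $\O$, there is a function $p\in L^{q'}_{loc}(\O)$ such that
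\begin{equation}\label{eq:deRham}
 \ell(w)=\int F:\nabla w\,dx=\int p\,\Div w\,dx
\end{equation}
for every $w\in W^{1,q}$ with compact support in $\O$. The function $p$ need not be integrable.

Throughout this section we fix an integer $N$ and consider permeable nodes of generation at most $N$. The objects defined below depend on $N$, but the constants do not. We write $\cp_z(Z)=\cp(r_z^{-1}Z)$.

\subsection{The Obstacles}
For a permeable node $z$, let $\cF_z$ be the set of blocked nodes $y$ of generation at most $N+1$ with $5D_y\subset2D_z$. We define
$$S_z=\sum_{y\in\cF_z}\zeta_y^4,\qquad\tilde\psi_z=\psi_z\,(1-\gamma^2S_z)_+,$$
and
$$Z_z=\{x\in\bar D_z:\,\tilde\psi_z(x)=0\},\qquad E_z=D_z\setminus Z_z.$$
Then $E_z\subset\supp\psi_z\subset\O$, and $S_z<\gamma^{-2}$ on $E_z$.

We apply Lemma~\ref{lem:Hardy} to $\cF_z$ and $\psi_z$. The factors $\gamma^2$ and $\gamma^{-2}$ cancel, so \eqref{eq:psi} also holds for $\tilde\psi_z$. By (ii),
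\begin{equation*}
 \cp_z(Z_z)\leq C\e_z\leq 2C\gamma.
\end{equation*}
For small $\gamma$, Theorem~\ref{thm:Corrector} can therefore be applied in $D_z$ after scaling. It provides a compact set $Z_z'\supset Z_z$ with $\cp_z(Z_z')\leq C\e_z$. We now fix $\gamma$ so small that, in addition, Lemma~\ref{lem:Dual} applies at the scale $r_z$ to $Z_y'\cup Z_z'$ whenever $y\sim z$ are permeable.

A permeable node $z$ is \emph{marginal} if $D_z\subset4D_y$ for some blocked node $y$ whose generation differs from that of $z$ by at most one. The factor $(1-\gamma^2S_z)_+$ was included for the sake of the next lemma.

\begin{lemma}\label{lem:Overlap}
Each point belongs to $E_z$ for at most $C$ marginal nodes $z$.
\end{lemma}
\begin{proof}
Given $x$, take a marginal node $z$ with $x\in E_z$ whose generation $n$ is minimal. Suppose that $x\in E_{z'}$ for marginal nodes $z'$ from $J$ different generations between $n+5$ and $N$. Then $x\in4D_y$ for at least $J/3$ blocked nodes $y$ with generations between $n+4$ and $N+1$. Each of the balls $5D_y$ contains $x$ and has diameter less than the radius of $D_z$, so $y\in\cF_z$. Hence $J/3\leq S_z(x)<\gamma^{-2}$. Within a single generation the balls $D_z$ have bounded overlap.
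\end{proof}

\subsection{Local Averages of the Pressure}
For $g\in C_c^\infty(D_z)$ we put
$$\|g\|_z=\|g\|_q+r_z\|\nabla g\|_q+\e_zr_z^{d/q}\|g\|_\infty.$$
Let $\nu_z$ be the density that Lemma~\ref{lem:Dual} provides for $Z_z'$ in the ball with center $z$ and radius $r_z$. It satisfies $\|\nu_z\|_\infty\leq Cr_z^{-d}$ and $\|\nu_z\|_z\leq Cr_z^{-d/q'}$. We define
$$p_z=\int p\,\nu_z\,dx,\qquad\bp^N=(p_z),\qquad F_z=\|F\|_{L^{q'}(E_z)}.$$
\begin{remark}\label{rem:Uniform}\rm
We have $|p_z|\leq Cr_z^{-d}\|p\|_{L^1(\supp\psi_z)}$, and this bound does not depend on $N$.
\end{remark}

\begin{lemma}\label{lem:Pressure}
For permeable nodes $y$ and $z$ we have
\begin{alignat}{2}
 \Big|\int(p-p_z)\,g\,dx\Big|&\leq CF_z\|g\|_z&\qquad&\forall\,g\in C_c^\infty(D_z\setminus Z_z'),\label{eq:LocalPressure}\\
 |p_y-p_z|&\leq Cr_z^{-d/q'}(F_y+F_z)&\qquad&\text{if }y\sim z.\label{eq:Difference}
\end{alignat}
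\end{lemma}
\begin{proof}
The function $g_0=g-\nu_z\int g$ has mean zero, and $\|g_0\|_z\leq C\|g\|_z$. Theorem~\ref{thm:Corrector} gives a field $w$ with compact support in $E_z$ such that $\Div w=g_0$ and $\|\nabla w\|_q\leq C\|g\|_z$. By \eqref{eq:deRham},
$$\int(p-p_z)g\,dx=\int p\,g_0\,dx=\int F:\nabla w\,dx,$$
which implies \eqref{eq:LocalPressure}.

For \eqref{eq:Difference} we may assume $r_z\leq r_y$. The ball with center $z$ and radius $r_z$ lies in $D_y\cap D_z$. By Lemma~\ref{lem:Dual} it carries a probability density $\nu$ that vanishes near $Z_y'\cup Z_z'$ and satisfies $\|\nu\|_y+\|\nu\|_z\leq Cr_z^{-d/q'}$. We apply \eqref{eq:LocalPressure} with $g=\nu$ at both nodes and subtract.
\end{proof}

\section{Analysis of the Coarse Pressure}\label{sec:Analysis}
Fix $u\in\hat V_q(\O)$. Our goal is to show that $\ell(u)=0$. We introduce the following sums over the nodes of generation $n$:
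$$a_n=\sum_{y\text{ blocked}}r_y^{-q}\|u\|_{L^q(4D_y)}^q\qquad\text{and}\qquad
 e_n=\sum_{z\text{ permeable}}\e_z^qr_z^{-q}\|u\|_{L^q(D_z)}^q.$$
They satisfy
\begin{equation}\label{eq:Small}
 \sum_{n\geq0}a_n<\infty\qquad\text{and}\qquad\lim_{n\to\infty}e_n=0.
\end{equation}
The first statement follows from Lemma~\ref{lem:Hardy}. For the second, note that $\lambda_z=0$ if the closure of $2D_z$ lies in $\O$. Hence \eqref{eq:Eigenvalue} gives
$$e_n\leq C\int_{\{\mathrm{dist}(x,\R^d\setminus\O)\leq C2^{-n}\}}|\nabla u|^q\,dx+C2^{-nq}\|u\|_q^q,$$
and $\nabla u=0$ almost everywhere outside $\O$.

A node is \emph{interior} if all nodes of the same generation adjacent to it, itself included, are permeable. Let $\chi_n$ be the sum of $\phi_z$ over the interior nodes of generation $n$, and let $\Sigma_n$ be the union of the supports of these functions. Two facts follow directly from the definitions.
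\begin{itemize}
\item[(a)] If $x\in\Sigma_n$, then every node $z$ of generation $n$ with $x\in\supp\phi_z$ is permeable. Thus $P_n\bs(x)$ is a convex combination of the corresponding values $s_z$, and $|\nabla P_n\bs(x)|$ is at most $C2^n$ times the largest difference between them.
\item[(b)] If $\chi_n(x)<1$, then there is a blocked node $y$ of generation $n$ with $|x-y|\leq3\sqrt d\,2^{-n}$. Every node $z$ of generation $n-1$, $n$ or $n+1$ with $x\in\supp\phi_z$ then satisfies $D_z\subset4D_y$, so it is marginal if it is permeable.
\end{itemize}
The coarse counterpart of $\ell(u)$ is the linear functional
\begin{equation}\label{eq:Lambda}
 \Lambda_n(\bs)=-\int\chi_n\,u\cdot\nabla P_n\bs\,dx=\int(P_n\bs)\,u\cdot\nabla\chi_n\,dx.
\end{equation}
The two expressions agree because $\Div u=0$ in $\R^d$ and $\chi_nP_n\bs\in C_c^\infty(\R^d)$ (cf. Remark~\ref{rem:Finite}).

\subsection{Consistency}
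\begin{lemma}\label{lem:Consistency}
We have $\ell(u)=\lim_{N\to\infty}\Lambda_N(\bp^N)$.
\end{lemma}
\begin{proof}
All nodes in this proof have generation $N$, and $r=2^{-N}$. Let $v=u*\rho_r$, where $\rho$ is a radial mollifier supported in $D$. Then $\Div v=0$. Since the first moments of $\rho$ vanish,
\begin{equation}\label{eq:Mollifier}
 r^{-1}\|u-v\|_q+\|\nabla(u-v)\|_q\longrightarrow0\qquad\text{as }N\to\infty.
\end{equation}
Moreover, if $y\sim z$, then
\begin{equation}\label{eq:vBound}
 r^j|\nabla^jv|\leq Cr^{-d/q}\|u\|_{L^q(D_y)}\qquad\text{on $\supp\phi_z$ for $j=0,1,2$}.
\end{equation}

For an interior node $z$, let $B_z$ be the cutoff of Lemma~\ref{lem:Cutoff}, scaled to $D_z$, for the set $\bigcup_{y\sim z}Z_y'$. By (i),
\begin{equation}\label{eq:Bz}
 \|I-B_z\|_{L^q(D_z)}+r\|\nabla B_z\|_{L^q(D_z)}\leq Cr^{d/q}\sum_{y\sim z}\e_y.
\end{equation}
We put $\sigma_z=(I-B_z)\phi_zv$ and
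$$u_N=\sum_{z\text{ interior}}B_z\phi_zv=\chi_Nv-\sum_{z\text{ interior}}\sigma_z.$$
Since $\bar D_z\setminus\O\subset Z_z'$, we have $u_N\in C_c^\infty(\O)^d$.

By \eqref{eq:DivB}, the function $\Div\sigma_z=(I-B_z):\nabla(\phi_zv)$ contains no derivative of $B_z$. It therefore follows from \eqref{eq:vBound} and \eqref{eq:Bz} that
\begin{equation}\label{eq:sigma}
 r^{-1}\|\sigma_z\|_q+\|\nabla\sigma_z\|_q+\sum_{y\sim z}\|\phi_y\Div\sigma_z\|_y
 \leq C\sum_{y\sim z}\e_yr^{-1}\|u\|_{L^q(D_y)}.
\end{equation}
The $q$-th powers of the right-hand sides sum to at most $Ce_N$. Every node that is not interior is adjacent to a blocked node, so \eqref{eq:vBound} also gives
\begin{equation}\label{eq:chi}
 \|\nabla((1-\chi_N)v)\|_q^q+\sum_{y\text{ permeable}}\|\phi_y\,v\cdot\nabla\chi_N\|_y^q\leq Ca_N.
\end{equation}
From \eqref{eq:Small}, \eqref{eq:Mollifier}, \eqref{eq:sigma} and \eqref{eq:chi} we conclude that the three quantities
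\begin{equation}\label{eq:Three}
 \|\nabla(u_N-u)\|_q,\qquad r^{-1}\|u_N-\chi_Nu\|_q,\qquad
 \sum_{y\text{ permeable}}\|\phi_y\Div u_N\|_y^q
\end{equation}
tend to zero. In particular $\ell(u_N)\to\ell(u)$.

The function $\phi_y\Div u_N$ vanishes unless $y$ is adjacent to an interior node. In that case $y$ is permeable, and the function belongs to $C_c^\infty(D_y\setminus Z_y')$ by the choice of the cutoffs $B_z$. Within one generation we have $\sum_yF_y^{q'}\leq C\|F\|_{q'}^{q'}$. Hence \eqref{eq:deRham}, \eqref{eq:LocalPressure}, \eqref{eq:Three} and H\"older's inequality give
\begin{align*}
 \ell(u_N)=\sum_y\int p\,\phi_y\Div u_N\,dx
 &=\int(P_N\bp^N)\Div u_N\,dx+o(1)\\
 &=-\int u_N\cdot\nabla P_N\bp^N\,dx+o(1).
\end{align*}
Finally, (a) and \eqref{eq:Difference} imply $r\|\nabla P_N\bp^N\|_{L^{q'}(\Sigma_N)}\leq C\|F\|_{q'}$. Both $u_N$ and $\chi_Nu$ are supported in $\Sigma_N$. By \eqref{eq:Three} we may therefore replace $u_N$ with $\chi_Nu$ in the last integral.
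\end{proof}

\subsection{Comparison of Different Mesh Sizes}
\begin{lemma}\label{lem:Telescope}
Let $\Phi:\R\to\R$ be $1$-Lipschitz and let $\bs=(\Phi(p_z))$, where $(p_z)=\bp^N$. Then
$$|\Lambda_N(\bs)-\Lambda_{n_0}(\bs)|\leq C\|F\|_{q'}\Big(\sum_{n\geq n_0}a_n\Big)^{1/q}\qquad\text{for }0\leq n_0<N.$$
\end{lemma}
\begin{proof}
Let $n_0\leq n<N$ and write $P_n$ for $P_n\bs$. The first expression in \eqref{eq:Lambda} and one integration by parts give
\begin{align*}
 \Lambda_{n+1}(\bs)-\Lambda_n(\bs)&=\int(P_{n+1}-P_n)\,u\cdot\nabla(\chi_n\chi_{n+1})\,dx\\
 &\qquad-\int\chi_{n+1}(1-\chi_n)\,u\cdot\nabla P_{n+1}\,dx
 +\int\chi_n(1-\chi_{n+1})\,u\cdot\nabla P_n\,dx.
\end{align*}
Note that $\nabla(\chi_n\chi_{n+1})$ vanishes wherever $\chi_n\chi_{n+1}$ equals $0$ or $1$. By (a), each integrand is thus bounded at $x$ by $C2^n|u(x)|$ times the largest difference $|s_y-s_z|$ between permeable nodes of generation $n$ or $n+1$ with $x\in\supp\phi_y\cap\supp\phi_z$. These nodes are adjacent, and $|s_y-s_z|\leq|p_y-p_z|$.

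Each integrand also vanishes unless $\chi_n(x)<1$ or $\chi_{n+1}(x)<1$. By (b), the nodes involved are then marginal, and $x\in4D_y$ for a blocked node $y$ of generation $n$ or $n+1$. It follows from \eqref{eq:Difference} and H\"older's inequality that
$$|\Lambda_{n+1}(\bs)-\Lambda_n(\bs)|\leq C(a_n+a_{n+1})^{1/q}\Big(\sum_zF_z^{q'}\Big)^{1/q'},$$
where $z$ runs over the marginal nodes of generations $n$ and $n+1$. We sum over $n$ and use H\"older's inequality once more. By Lemma~\ref{lem:Overlap}, the sum of $F_z^{q'}$ over all marginal nodes is at most $C\|F\|_{q'}^{q'}$.
\end{proof}

\subsection{The Density Theorem}
\begin{theorem}\label{thm:Main}
Let $d\geq2$ and $2\leq q<\infty$, and let $\O\subset\R^d$ be an open set of finite measure. Then $V_q(\O)=\hat V_q(\O)$.
\end{theorem}
\begin{proof}
By the Hahn-Banach theorem it suffices to show that $\ell(u)=0$ for $\ell$ and $u$ as above.

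Fix $n_0$. According to Remark~\ref{rem:Finite} and Remark~\ref{rem:Uniform}, there is a number $M$, independent of $N>n_0$, such that $|p_z|\leq M$ for all permeable nodes of generation $n_0$. We split $\bp^N=\bs'+\bs''$, where
$$s_z'=\max\{-M,\min\{p_z,M\}\}.$$
The second expression in \eqref{eq:Lambda} and (b) give
$$|\Lambda_N(\bs')|\leq M\int_\O|u|\,|\nabla\chi_N|\,dx\leq CM|\O|^{1/q'}a_N^{1/q}.$$
The remainder $s_z''$ is a $1$-Lipschitz function of $p_z$. It vanishes in generation $n_0$, so $\Lambda_{n_0}(\bs'')=0$. By Lemma~\ref{lem:Telescope} we therefore have
$$|\Lambda_N(\bp^N)|\leq CM|\O|^{1/q'}a_N^{1/q}+C\|F\|_{q'}\Big(\sum_{n\geq n_0}a_n\Big)^{1/q}.$$
We first let $N\to\infty$ and then let $n_0\to\infty$. In view of \eqref{eq:Small} and Lemma~\ref{lem:Consistency}, the result is $\ell(u)=0$.
\end{proof}

\begin{remark}\label{rem:Exterior}\rm
Heywood's example shows that the assumption $|\O|<\infty$ cannot simply be dropped. The conclusion does extend to every open set with bounded complement. Multiply $u\in\hat V_q(\O)$ by a cutoff that equals $1$ on $RD$ and vanishes outside $2RD$, and correct the divergence in the annulus by Bogovski\u{\i}'s operator. The resulting field belongs to $\hat V_q(\O\cap2RD)=V_q(\O\cap2RD)$ and tends to $u$ as $R\to\infty$.
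\end{remark}

\section{Consequences for the Stokes Problem}\label{sec:Consequences}
\begin{corollary}\label{cor:Uniqueness}
If $|\O|<\infty$, then for every $f\in H^{-1}(\O)^d$ there is exactly one $u\in H^1_0(\O)^d$ that satisfies \eqref{eq:Stokes} for some distribution $p$.
\end{corollary}
\begin{proof}
Existence follows from the Riesz representation theorem in $V_2(\O)$ and de Rham's theorem. The difference of two solutions belongs to $\hat V_2(\O)=V_2(\O)$ and is orthogonal to $\cV(\O)$, so it is zero.
\end{proof}

The local constructions also give stability under rough perturbations of the domain. Recall that closed subspaces $Y_j$ converge to $Y$ in the sense of Mosco if every element of $Y$ is a strong limit of elements of $Y_j$, and every weak limit of elements of $Y_j$ along a subsequence belongs to $Y$.

\begin{corollary}\label{cor:Mosco}
Let $\O_j$ and $\O$ be open subsets of $D$. If $W^{1,q}_0(\O_j)$ converges to $W^{1,q}_0(\O)$ in the sense of Mosco, then $V_q(\O_j)$ converges to $V_q(\O)$ in the same sense.
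\end{corollary}
\begin{proof}
Weak limits belong to $\hat V_q(\O)=V_q(\O)$. For the other condition it suffices to approximate a field $u\in\cV(\O)$ supported in one component of $\O$. Cover $\supp u$ by finitely many balls $D_i$ with closures in $\O$ and with connected union. Constants may now depend on $u$ and on these balls.

Take $\psi\in C_c^\infty(\O)$ equal to $1$ near $\bigcup_i\bar D_i$, and $\psi_j\in C_c^\infty(\O_j)$ with $\psi_j\to\psi$ in $W^{1,q}$. Then $\psi-\psi_j=1$ on $Z_j=\bigcup_i\bar D_i\setminus\O_j$, so $\cp(Z_j)\to0$. For large $j$ we apply Theorem~\ref{thm:Corrector} in each $D_i$, with parameters $\e_j\to0$. The union $Z_j'$ of the resulting sets satisfies $\cp(Z_j')\to0$.

Let $B_j$ be the cutoff of Lemma~\ref{lem:Cutoff} for $Z_j'$. Then $B_ju\in C_c^\infty(\O_j)^d$ and $B_ju\to u$ in $W^{1,q}$. The functions $g_j=\Div(B_ju)=(B_j-I):\nabla u$ have mean zero, vanish near $Z_j'$, are uniformly bounded, and tend to zero in $W^{1,q}$.

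We split $g_j$ by a fixed partition of unity subordinate to the balls $D_i$. The integrals of the pieces sum to zero and tend to zero. We remove them along a spanning tree of the intersection graph of the balls, using densities from Lemma~\ref{lem:Dual} that lie in the intersections and avoid $Z_j'$. Theorem~\ref{thm:Corrector} then provides fields $w_j$ with compact support in $\O_j$ such that $\Div w_j=g_j$ and $w_j\to0$ in $W^{1,q}$. The fields $B_ju-w_j\in V_q(\O_j)$ converge to $u$.
\end{proof}

For $q=2$, Mosco convergence is equivalent to strong convergence of the orthogonal projections. Thus the Stokes velocities converge along every sequence of open subsets of $D$ along which the solutions of the Dirichlet problem for the Poisson equation converge, for all data, to those on $\O$.

\section{Concluding Remarks}\label{sec:Conclusions}
The two classical spaces of divergence free fields coincide on every open set of finite measure when $2\leq q<\infty$. The proof uses no global inf-sup condition. Its place is taken by the local estimate \eqref{eq:LocalPressure}, which is available wherever a scalar eigenvalue lies below a fixed threshold.

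The range $1<q<2$ is not covered. The essential use of $q\geq2$ is in Lemma~\ref{lem:Averaging}, and we do not know whether Lemma~\ref{lem:Cutoff} holds for smaller $q$. Another open question is whether a discrete version of Theorem~\ref{thm:Corrector} leads to Stokes solvers whose convergence is independent of the pore geometry.

\appendix
\section{Proof of the Averaging Lemma}\label{append:Averaging}
Let $f$ be as in Lemma~\ref{lem:Averaging} and put $g=f+\omega\cdot\nabla_xf$. Let $G_\omega\in W^{1,q}(\R^{d+1})$ be the image of $g(\cdot,\omega)$ under a bounded linear right inverse of the trace. Since $f(x,\omega)=\int_0^\infty e^{-t}g(x-t\omega,\omega)\,dt$, we have $\int_\bS f\,d\omega=\cA G$, where
$$\cA G(x)=\int_\bS\int_0^\infty e^{-t}\,G_\omega(x-t\omega,0)\,dt\,d\omega.$$
It suffices to prove
\begin{equation}\label{eq:A}
 \|\cA G\|_{W^{1,q}(\R^d)}^q\leq C\int_\bS\|G_\omega\|_{W^{1,q}(\R^{d+1})}^q\,d\omega.
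\end{equation}
The map $\omega\mapsto G_\omega$ is continuous, and $\cA$ is bounded into $L^q(\R^d)$ by the trace theorem. By approximation we may therefore assume that $G_\omega$ takes finitely many values, all of them in $C_c^\infty(\R^{d+1})$.

\subsection{}\quad Let $q=2$. If $\hat g(\xi,\omega)$ is the Fourier transform of the trace of $G_\omega$, then the Cauchy-Schwarz inequality gives
$$|\widehat{\cA G}(\xi)|^2=\Big|\int_\bS\frac{\hat g(\xi,\omega)}{1+i\omega\cdot\xi}\,d\omega\Big|^2
 \leq\frac{C}{1+|\xi|}\int_\bS|\hat g(\xi,\omega)|^2\,d\omega,$$
because $\int_\bS(1+|\omega\cdot\xi|^2)^{-1}\,d\omega\leq C(1+|\xi|)^{-1}$ for $d\geq2$. We multiply by $(1+|\xi|)^2$, integrate, and use the trace inequality from $H^1(\R^{d+1})$ to $H^{1/2}(\R^d)$. This proves \eqref{eq:A} for $q=2$ and for all families with values in $H^1$. The argument is that of \cite{GLPS}.

\subsection{}\quad Let $2<q<\infty$, and let $M_\omega$ be the Hardy-Littlewood maximal function of $|G_\omega|+|\nabla G_\omega|$. For every $s>0$, Lipschitz truncation (cf. \cite[Section~6.6.3]{EG}) gives a splitting $G_\omega=G_\omega'+G_\omega''$ such that $\|G_\omega'\|_{W^{1,\infty}}\leq Cs$ and $G_\omega''=0$ on $\{M_\omega\leq s\}$. Hence
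$$\|G_\omega''\|_{H^1}^2\leq C\int_{\{M_\omega>s\}}M_\omega^2.$$
Clearly $|\cA G'|+|\nabla\cA G'|\leq C_3s$. The case $q=2$ and Chebyshev's inequality then yield
$$\big|\{|\cA G|+|\nabla\cA G|>2C_3s\}\big|\leq Cs^{-2}\int_\bS\Big(\int_{\{M_\omega>s\}}M_\omega^2\Big)\,d\omega.$$
We multiply by $s^{q-1}$ and integrate over $s>0$. Since $q>2$, the result is
$\|\cA G\|_{W^{1,q}}^q\leq C\int_\bS\|M_\omega\|_{L^q(\R^{d+1})}^q\,d\omega$, and \eqref{eq:A} follows from the maximal inequality.

\end{document}
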